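\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\pa}{\partial}
\newcommand{\bm}[1]{\boldsymbol{#1}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}

\title{The Coupled KP Hierarchy and\\ a Characterization of Prym Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The reduction of the 2-component KP hierarchy to the coupled KP hierarchy
is shown to follow, for non-zero coupling, from the vanishing of two
scalar fields. Prym varieties of unramified double coverings meet this
condition. Conversely, if the theta function of an indecomposable
principally polarized abelian variety solves the three lowest coupled KP
equations, then the variety is a Prym variety or a limit of Prym
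varieties. This is an analogue of Novikov's conjecture, and it holds
without any genericity assumption.
\end{abstract}

\section{Introduction}
Soliton equations with Pfaffian solutions have been found several times
over the last four decades. The coupled Kadomtsev-Petviashvili (cKP)
hierarchy of Hirota and Ohta \cite{HO} is also known as the DKP hierarchy
\cite{JM,KL1} and as the Pfaff lattice \cite{AHM}. Kakei \cite{K} obtained
it from the 2-component KP hierarchy by imposing a symmetry on the
dressing operator. Later work has treated its linear problem \cite{Tak},
the relation between the two kinds of $\tau$-functions \cite{LO}, and
matrix extensions of the dressing construction \cite{CD}.

These works start from the full symmetry, or from a generating identity
for the whole hierarchy. They leave open how little is needed to
recognize the reduction. In particular, they do not say which abelian
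varieties carry solutions of the lowest equations,
\begin{equation}\label{bilin}
\begin{aligned}
&(D_1^4-4D_1D_3+3D_2^2)\,\tau\cdot\tau=24\,\tilde\sigma\sigma,\\
&(D_1^3+2D_3+3D_1D_2)\,\sigma\cdot\tau=0,\\
&(D_1^3+2D_3-3D_1D_2)\,\tilde\sigma\cdot\tau=0 .
\end{aligned}
\end{equation}
Here $D_1,D_2,D_3$ are the Hirota derivatives in $x=t_1$, $y=t_2$, $t=t_3$.

To state the question precisely, let $(X,\Theta)$ be a complex principally
polarized abelian variety (ppav) of dimension $g\ge2$, with Riemann theta
function $\theta$. We say that $X$ \emph{admits a theta solution} if there
are vectors $U_0,U_1,U_2,U_3\in\IC^g$ with $U_1\ne0$, and a quadratic form
$Q$ in four variables, such that
\begin{equation}\label{theta}
\tau_n=e^{Q(n,x,y,t)}\,\theta(Z+nU_0+xU_1+yU_2+tU_3)
\end{equation}
gives a solution $(\sigma,\tau,\tilde\sigma)=(\tau_{-1},\tau_0,\tau_1)$ of
(\ref{bilin}) for every $Z\in\IC^g$.

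For the KP equation the corresponding question is Novikov's conjecture,
proved by Shiota \cite{S1}: the indecomposable ppav's that occur are the
Jacobians. Analogues for Prym varieties, based on the BKP, Veselov-Novikov
and Landau-Lifshitz equations, were studied by Taimanov, Shiota, and
Beauville and Debarre (see \cite{Tai,S2,BD} and the survey \cite{KS}).
They concern ramified or otherwise special coverings, and they either
identify one component of the locus of solutions or need extra hypotheses.
The BKP equation in fact has theta-function solutions that do not come from
Prym varieties. Krichever \cite{Kr2} characterized the Prym varieties of
coverings with two branch points by a linear equation. For general
unramified coverings, Grushevsky and Krichever \cite{GK} gave a criterion
by a pair of quadrisecant planes, which is a partial difference equation.
To our knowledge, no unconditional criterion by nonlinear differential
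equations has been given for them.

In this article we show that (\ref{bilin}) is such a criterion. Let
$\cP_g$ be the set of Prym varieties of connected unramified double
coverings of smooth curves of genus $g+1$, and let $\overline{\cP}_g$ be
its closure in the moduli space of ppav's. We prove three statements.
\begin{itemize}
\item[{\bf (A)}] {\it For non-zero coupling, the symmetry of \cite{K} is
equivalent, up to a constant gauge transformation, to the vanishing of two
entries of the first coefficient of the dressing operator.}
\item[{\bf (B)}] {\it Every indecomposable member of $\cP_g$ admits a theta
solution.}
\item[{\bf (C)}] {\it Every indecomposable ppav that admits a theta solution
belongs to $\overline{\cP}_g$.}
\end{itemize}
The main result is (C). Together with (B), it shows that the indecomposable
ppav's admitting a theta solution form a dense subset of
$\overline{\cP}_g$. This locus has dimension $3g$ for $g\ge5$ and is a
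proper subvariety for $g\ge6$.

Statement (A), made precise in Section 3, is a counterpart of the
``turning point'' theorem of Krichever and Zabrodin for the CKP hierarchy
\cite{KZ1}. Statement (B) is close in content to Fay's identities for Prym
theta functions \cite{F} (see also \cite{BD}), and we obtain it as a short
application of (A). The proof of (C) adapts the order-by-order method of
Arbarello and De Concini \cite{AD} to the $2\times2$ linear problem of
\cite{K}. It produces a family of pairs of quadrisecants, to which the
theorem of \cite{GK} applies.

\section{Dressing operator for the 2-component KP hierarchy}
We first recall standard facts \cite{JM,KL2}. The dressing operator
$\bm W=1+\sum_{j\ge1}\bm w_j\pa_x^{-j}$ has $2\times2$ matrix coefficients,
which are formal power series in the times $t^{(a)}_n$ ($a=1,2$; $n\ge1$).
Here $\pa_x=\pa/\pa t^{(1)}_1+\pa/\pa t^{(2)}_1$. With the diagonal matrix
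units $\bm E_a$, it obeys
\[
\frac{\pa\bm W}{\pa t^{(a)}_n}
=\left[\bm W\bm E_a\pa_x^n\bm W^{-1}\right]_+\bm W-\bm W\bm E_a\pa_x^n ,
\]
where $[\,\cdot\,]_+$ discards the negative powers of $\pa_x$. Multiplying
$\bm W$ on the right by a constant diagonal operator $1+O(\pa_x^{-1})$
preserves these equations. We call this a gauge transformation.

The $\tau$-functions $\cT_m$ ($m\in\IZ$) are related to $\bm W$ by
\begin{equation}\label{wtau}
\begin{aligned}
(\bm w_1)_{aa}&=-\pa\log\cT_0/\pa t^{(a)}_1,\\
\textstyle\sum_j(\bm w_j)_{12}\,z^{1-j}
&=\pm\,\cT_1(t^{(1)},t^{(2)}-[z^{-1}])/\cT_0,\\
\textstyle\sum_j(\bm w_j)_{21}\,z^{1-j}
&=\pm\,\cT_{-1}(t^{(1)}-[z^{-1}],t^{(2)})/\cT_0,
\end{aligned}
\end{equation}
with $[z^{-1}]=(z^{-n}/n)_{n\ge1}$. They satisfy the Toda equation
\begin{equation}\label{toda}
D_{t^{(1)}_1}D_{t^{(2)}_1}\,\cT_m\cdot\cT_m=\pm2\,\cT_{m+1}\cT_{m-1}.
\end{equation}
The signs depend on conventions and will not matter.

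From now on we restrict the times to the subspace
\begin{equation}\label{slice}
t^{(1)}_n=t_n,\qquad t^{(2)}_n=(-1)^{n-1}t_n .
\end{equation}
Put $\pa_n=\pa/\pa t_n$, $\bm E=\bm E_1-\bm E_2$ and
$\bm A_n=\bm E^{n-1}\pa_x^n$. Then
\begin{equation}\label{sato}
\pa_n\bm W=\bm B_n\bm W-\bm W\bm A_n,\qquad
\bm B_n=\left[\bm W\bm A_n\bm W^{-1}\right]_+ .
\end{equation}
We use the anti-involution
\[
\bm P^\sharp=\bm J\bm P^*\bm J^{-1},\qquad
\bm J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},
\]
where $*$ is the formal adjoint combined with transposition. It sends a
matrix to its adjugate, and $\bm A_n^\sharp=-\bm A_n$. In terms of formal
operators, the reduction of \cite{K} to the cKP hierarchy is
\begin{equation}\label{sym}
\bm W^\sharp\bm W=1\qquad\mbox{on the subspace (\ref{slice})}.
\end{equation}

For an arbitrary solution, $\widehat{\bm W}=(\bm W^\sharp)^{-1}$ satisfies
(\ref{sato}) with $-\bm B_n^\sharp$ in place of $\bm B_n$. Hence the
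operators $\bm N=\bm W^\sharp\bm W$ and $\bm G_n=\bm B_n+\bm B_n^\sharp$
obey
\begin{equation}\label{NG}
\pa_n\bm N-[\bm A_n,\bm N]=\bm W^\sharp\bm G_n\bm W,\qquad
\bm G_n=-\left[\widehat{\bm W}\,[\bm A_n,\bm N]\,\bm W^{-1}\right]_+ .
\end{equation}

\section{Criterion for the reduction to the coupled KP hierarchy}
Put $\tilde v=-(\bm w_2)_{12}$ and $v=-(\bm w_2)_{21}$. The precise form of
(A) is as follows.
\begin{quote}\it
Suppose that $v$ and $\tilde v$ do not both vanish identically on
(\ref{slice}). Then $\bm W$ is gauge equivalent to an operator satisfying
(\ref{sym}) if and only if
\begin{equation}\label{crit}
(\bm w_1)_{12}=(\bm w_1)_{21}=0\qquad\mbox{on the subspace (\ref{slice})}.
\end{equation}
\end{quote}
The hypothesis on $v,\tilde v$ is needed, because a direct sum of two
unrelated KP solutions satisfies (\ref{crit}).

Condition (\ref{sym}) gives $\bm w_1=\bm w_1^\sharp$, so $\bm w_1$ is
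scalar, as was observed in \cite{K}. Since (\ref{crit}) is gauge invariant,
it is necessary.

Conversely, let $\bm w_1={\rm diag}(\alpha,\beta)$. Then
\begin{align*}
\bm B_2&=\bm E\pa_x^2+[\bm w_2,\bm E]-2\bm E\bm w_{1,x},\\
\bm B_3&=\pa_x^3-3\bm w_{1,x}\pa_x
-3(\bm w_{2,x}+\bm w_{1,xx}-\bm w_{1,x}\bm w_1),
\end{align*}
and the coefficients of $\pa_x^{-1}$ in (\ref{sato}) read
\begin{align}
\pa_2\bm w_1&=[\bm E,\bm w_3]+\bm E(2\bm w_{2,x}+\bm w_{1,xx})
+([\bm w_2,\bm E]-2\bm E\bm w_{1,x})\bm w_1,\label{w2}\\
\pa_3\bm w_1&=3\bm w_{3,x}+3\bm w_{2,xx}+\bm w_{1,xxx}
-3\bm w_{1,x}(\bm w_2+\bm w_{1,x})\nonumber\\
&\qquad-3(\bm w_{2,x}+\bm w_{1,xx}-\bm w_{1,x}\bm w_1)\bm w_1 .\label{w3}
\end{align}
The off-diagonal part of (\ref{w2}) gives
$(\bm w_3)_{12}=\tilde v_x-\beta\tilde v$ and
$(\bm w_3)_{21}=v_x-\alpha v$. The off-diagonal part of (\ref{w3}) then
becomes $\tilde v(\alpha-\beta)_x=v(\alpha-\beta)_x=0$. Thus
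$\alpha_x=\beta_x$. Writing $u=-\alpha_x$, we have
\begin{equation}\label{B2}
\bm B_2=\bm E\pa_x^2+2\begin{pmatrix}u&\tilde v\\-v&-u\end{pmatrix}.
\end{equation}
Therefore $\bm G_2=0$, and (\ref{NG}) gives
$\pa_2\bm N=[\bm E\pa_x^2,\bm N]$. The commutator raises the order of a
non-zero off-diagonal part by two, so
$\bm N=1+\sum_j\bm N_j\pa_x^{-j}$ is diagonal. Its first coefficient is
$\bm N_1=(\alpha-\beta)\bm E$.

Since $\bm N$ commutes with $\bm E$, we may set
\[
\bm C=\bm W\bm E\bm W^{-1}=\widehat{\bm W}\bm E\widehat{\bm W}^{-1}
=\bm E+[\bm w_2,\bm E]\,\pa_x^{-2}+\cdots .
\]
Differentiating both expressions with respect to $t_n$ gives
$[\bm G_n,\bm C]=0$.

Suppose that some $\bm N_m$ depends on $x$, and take $m$ minimal. The
leading term of $[\bm A_n,\bm N]$ is
$n\bm E^{n-1}\bm N_{m,x}\pa_x^{n-1-m}$. By (\ref{NG}) we have $\bm G_m=0$,
and hence $\pa_m\bm N_1=m\bm E^{m-1}\bm N_{m,x}$. Using (\ref{NG}) again,
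\[
\bm G_{m+2}=h\bm E\pa_x+(\mbox{a matrix}),\qquad
h=-\frac{m+2}{m}\,\pa_m(\alpha-\beta)\ne0 .
\]
The coefficient of $\pa_x^{-1}$ in $[\bm G_{m+2},\bm C]=0$ is
$h[\bm E,[\bm w_2,\bm E]]$. This forces $v=\tilde v=0$, a contradiction.

So $\bm N$ is independent of $x$, and by (\ref{NG}) it is constant. As
$\bm N^\sharp=\bm N$, the operator $\bm W\bm N^{-1/2}$ satisfies
(\ref{sym}). This proves (A).

After this gauge transformation $v,\tilde v$ are unchanged and
$\bm w_1=-F_x$, where $F=\frac12\log\cT_0$ and $u=F_{xx}$. The diagonal
part of (\ref{w2}) gives
\[
\bm B_3=\pa_x^3+3u\pa_x+\frac32u_x
+3\begin{pmatrix}F_{xy}/2&\tilde v_x\\ v_x&-F_{xy}/2\end{pmatrix}.
\]
As in \cite{K}, the equation $[\pa_y-\bm B_2,\pa_t-\bm B_3]=0$ yields
\begin{equation}\label{cKP}
\begin{aligned}
&\pa_x\left(F_{xxxx}+6F_{xx}^2+3F_{yy}-4F_{xt}-12v\tilde v\right)=0,\\
&2v_t+v_{xxx}+6uv_x+3v_{xy}+6F_{xy}v=0,\\
&2\tilde v_t+\tilde v_{xxx}+6u\tilde v_x-3\tilde v_{xy}-6F_{xy}\tilde v=0 .
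\end{aligned}
\end{equation}
For $\tau=e^F$, $\sigma=v\tau$ and $\tilde\sigma=\tilde v\tau$, these are
the equations (\ref{bilin}) divided by $\tau^2$, with the first one
differentiated once.

By (\ref{wtau}), the criterion (\ref{crit}) says that $\cT_{\pm1}=0$ on
(\ref{slice}). There we then have
$\pa\cT_{\pm1}/\pa t^{(1)}_1=-\pa\cT_{\pm1}/\pa t^{(2)}_1$, so that
(\ref{wtau}) and (\ref{toda}) give
\begin{equation}\label{vsq}
\tilde v^2=\pm\,\cT_2/\cT_0,\qquad v^2=\pm\,\cT_{-2}/\cT_0 .
\end{equation}

We now construct special solutions. A smooth curve $\Gamma$ with two points
$P_a$ and local parameters $z_a^{-1}$ defines $\tau$-functions
\cite{Kr1,KZ2}
\begin{equation}\label{fg}
\cT_m=\pm\, e^{\tilde Q}\,
\tilde\theta\Bigl(e+md+\sum_{a,n}t^{(a)}_nU^{(a)}_n\Bigr).
\end{equation}
Here $\tilde\theta$ is the theta function of $\Gamma$, the vector $e$ is
arbitrary, and $\tilde Q$ is a polynomial of degree at most two in $m$ and
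the times, independent of $e$. The vector $d$ represents $\pm(P_1-P_2)$,
and $\sum_nU^{(a)}_nz_a^{-n}/n$ is, up to a common sign, the Abel map based
at $P_a$.

Let $\Gamma$ have an involution $\iota$ without fixed points, and assume
that its Prym variety $(X,\Theta)$ is indecomposable. Take $P_1$ general,
$P_2=\iota P_1$ and $z_2\circ\iota=-z_1$. Then
$U^{(2)}_n=(-1)^n\iota U^{(1)}_n$. On (\ref{slice}) the time $t_n$ is
therefore multiplied by $U_n=(1-\iota)U^{(1)}_n$. This vector is tangent
to $X$, and $U_1\neq0$.

By Mumford \cite{M}, the line bundles on $\Gamma$ whose norm is the
canonical bundle of $\Gamma/\iota$ form two translates $X^\pm$ of $X$,
which are exchanged by adding $P_1-P_2$. The theta divisor of $\Gamma$
contains $X^-$ and cuts out $2\Theta$ on $X^+$. Let $e$ be the point of
$X^+$ corresponding to a general $Z\in\IC^g$, and let $U_0\in\IC^g$
represent $2d\in X$. On (\ref{slice}), Mumford's theorem gives
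$\cT_{\pm1}=0$. Two theta functions with the same divisor differ by the
exponential of a quadratic polynomial, so for $t_4=t_5=\cdots=0$ it also
gives
\[
\cT_{2n}=\pm\, e^{\lambda_Z(n,x,y,t)}\,\tau_n^2 .
\]
Here $\tau_n$ has the form (\ref{theta}) with $Q$ independent of $Z$, and
$\lambda_Z$ is affine in $(n,x,y,t)$.

By (\ref{vsq}) we have $\tilde v=c\tau_1/\tau_0$ and
$v=c'\tau_{-1}/\tau_0$, with constants satisfying $(cc')^4=1$. Thus (A)
applies and (\ref{cKP}) holds. Only the product $cc'$ enters (\ref{cKP}).
By analyticity one of its four values works for all $Z$, and we absorb that
value in the coefficient of $n^2$ in $Q$.

The bracket in the first line of (\ref{cKP}) is now a meromorphic function
on $X$, with poles only on $\Theta$, which is killed by $\pa_x$. Since
$\Theta$ is irreducible and ample, $\theta_x$ does not vanish identically
on it. Consequently
\begin{equation}\label{pole}
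\mbox{$\pa_x$ raises by one the order of a pole along any translate of
$\Theta$.}
\end{equation}
So the bracket is constant. We absorb it in the coefficient of $y^2$ in
$Q$, which does not occur in the other two equations. This proves (B).

\section{Wave function for a theta solution}
We turn to (C). Let $X$ be indecomposable and admit a theta solution. We
identify $\pa_x,\pa_y,\pa_t$ with the constant vector fields $U_1,U_2,U_3$.
For a function $f$ on $\IC^g$ we write $f_n(Z)=f(Z+nU_0)$, and $\Theta_n$
denotes the divisor of $\theta_n$. Put
\[
F_n=\log\tau_n,\quad \ell_n=F_{n+1}-F_n,\quad m_n=F_{n+1}+F_n,\quad
u_n=F_{n,xx},\quad r_n=e^{\ell_n-\ell_{n-1}} .
\]
The second derivatives of $F_n$, the first derivatives of $\ell_n$, and
$r_n$ are meromorphic functions on $X$, evaluated at the argument of
$\theta$ in (\ref{theta}). The form $Q$ changes them only by additive or
multiplicative constants. Hence (\ref{bilin}) amounts to two identities on
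$X$, valid for every value of the omitted index $n$:
\begin{align}
&F_{xxxx}+6F_{xx}^2+3F_{yy}-4F_{xt}=12r,\label{K1}\\
&2\ell_t+\ell_{xxx}+3\ell_xm_{xx}+\ell_x^3-3m_{xy}-3\ell_x\ell_y=0 .
\label{K2}
\end{align}

If $U_0=0$ in $X$, then $r$ is constant. After a multiple of $U_1$ is added
to $U_3$, eq.\ (\ref{K1}) becomes
$(D_1^4-4D_1D_3+3D_2^2+{\rm const})\,\theta\cdot\theta=0$. By Shiota's
theorem \cite{S1}, this equation with $U_1\neq0$ implies that $X$ is a
Jacobian, and Jacobians belong to $\overline{\cP}_g$ \cite{B}. We may
therefore assume that $U_0\ne0$ in $X$, that is, $\Theta_1\ne\Theta$.

Taking the difference of (\ref{K1}) in $n$ and adding twice the
$x$-derivative of (\ref{K2}) eliminates $t$:
\begin{equation}\label{K3}
\begin{aligned}
4(r_{n+1}-r_n)={}&\ell_{xxxx}+\ell_{yy}+4\ell_{xx}m_{xx}+2\ell_xm_{xxx}\\
&+2\ell_x^2\ell_{xx}-2m_{xxy}-2(\ell_x\ell_y)_x .
\end{aligned}
\end{equation}
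Let $T$ be the shift $n\mapsto n+1$, and introduce
\begin{align*}
H^+&=\pa_x^2-\pa_y+2u_n-2r_nT^{-1},\\
H^-&=e^{\ell_n}(\pa_x^2+\pa_y+2u_{n+1})e^{-\ell_n}-2T .
\end{align*}
The equations $H^\pm\psi=0$ say that, for each $n$, the column vector
$(\psi_n,-e^{-\ell_{n-1}}\psi_{n-1})$ is annihilated by $\pa_y-\bm B_2$,
where $\bm B_2$ is formed from $(\tau_{n-1},\tau_n,\tau_{n+1})$ as in
(\ref{B2}); compare \cite{Tak}. Eq.\ (\ref{K3}) is equivalent to an
operator identity of Manakov type,
\begin{equation}\label{triple}
(H^++2\ell_{n,xx})H^-=(H^--2\ell_{n,xx})H^+ ,
\end{equation}
which is verified in the appendix.

We shall solve $H^\pm\psi=0$, at $t=0$, by a formal wave function
\begin{equation}\label{wave}
\psi_n=\Lambda^ne^{zx+\omega y}\,
\frac{\theta(Z+nU_0+xU_1+yU_2+p)}{\theta(Z+nU_0+xU_1+yU_2)} .
\end{equation}
The unknowns are series in $z^{-1}$ with constant coefficients,
\[
p=\sum_{j\ge1}V_jz^{-j}\quad(V_j\in\IC^g),\qquad
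\omega=z^2+O(1),\qquad \Lambda=z^2+O(z).
\]
With $S=\log(\theta(Z+p)/\theta(Z))$, the errors
$\cE^\pm=\psi^{-1}H^\pm\psi$ are
\begin{align*}
\cE^+&=(z+S_x)^2+S_{xx}+2u-\omega-S_y-2r\Lambda^{-1}e^{S_{-1}-S},\\
\cE^-&=(z+S_x-\ell_x)^2+S_{xx}-\ell_{xx}+2u_1+\omega+S_y-\ell_y
-2\Lambda e^{S_1-S}.
\end{align*}
Their coefficients are meromorphic functions on $X$. In terms of
$\chi_n=\tau_n\psi_n$ we have
\begin{equation}\label{chi}
\begin{aligned}
\chi_0\tau_0\,\cE^+&=(D_1^2-D_2)\,\chi_0\cdot\tau_0-2\tau_1\chi_{-1},\\
\chi_0\tau_1\,\cE^-&=(D_1^2+D_2)\,\chi_0\cdot\tau_1-2\tau_0\chi_1 .
\end{aligned}
\end{equation}
Hence $\theta(Z+p)\theta\,\cE^+$ and $\theta(Z+p)\theta_1\cE^-$ have entire
coefficients.

The construction rests on the following statement, proved in the appendix.
\begin{quote}\it
There exist a $\IC$-algebra $\cB$ of meromorphic functions on $X$ and a
linear space $\cV$ of constant vector fields with two properties.

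{\rm (i)} The space $\cV$ contains $\pa_x$ and $\pa_y$. The algebra $\cB$
is stable under $\cV$ and under translation by $\pm U_0$. It contains $r$,
$DD'\log\theta$ and $D\log(\theta_1/\theta)$ for all $D,D'\in\cV$.

{\rm (ii)} Let $R^\pm\in\cB$ be such that $\theta^2R^+$ and
$\theta\theta_1R^-$ are entire and
\begin{equation}\label{closed}
\pa_xR^-=R^+-R^+_1 .
\end{equation}
Then there are $D\in\cV$ and constants $c^\pm$ such that
\begin{equation}\label{exact}
R^+=\pa_xD\log\theta+c^+,\qquad R^-=D\log(\theta/\theta_1)+c^- .
\end{equation}
\end{quote}

Assume that $p,\omega,\Lambda$ have been chosen, with all $V_j$ in $\cV$,
so that
\begin{equation}\label{ind}
\cE^+=z^{-s}R^++O(z^{-s-1}),\qquad \cE^-=z^{1-s}R^-+O(z^{-s}).
\end{equation}
For $s=0$ this holds with $p=0$ and $\omega=\Lambda=z^2$. Each coefficient
of $S$ is a linear combination of derivatives of $\log\theta$, of positive
order, along fields in $\cV$. So $R^\pm\in\cB$ by (i). By (\ref{chi}), the
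functions $\theta^2R^+$ and $\theta\theta_1R^-$ are entire.

For a series $G$ with coefficients meromorphic on $X$, the Leibniz rule
gives
\begin{align*}
\psi^{-1}H^+(G\psi)&=\cE^+G+2(z+S_x)G_x+G_{xx}-G_y\\
&\qquad+2r\Lambda^{-1}e^{S_{-1}-S}(G-G_{-1}),\\
\psi^{-1}H^-(G\psi)&=\cE^-G+2(z+S_x-\ell_x)G_x+G_{xx}+G_y\\
&\qquad+2\Lambda e^{S_1-S}(G-G_1).
\end{align*}
Apply (\ref{triple}) to $\psi$ and use these formulas with $G=\cE^-$ and
$G=\cE^+$ respectively. The products $\cE^+\cE^-$ cancel. The coefficient
of $z^{2-s}$ in what remains is exactly (\ref{closed}). Thus (ii) applies,
and we make the replacements
\[
p\to p-\tfrac12Dz^{-s-1},\qquad \omega\to\omega+c^+z^{-s},\qquad
\Lambda\to\Lambda+\tfrac12c^-z^{1-s},
\]
where $D$ is regarded as a vector in $\IC^g$. They change $\cE^+$ and
$\cE^-$ by
\[
-z^{-s}(\pa_xD\log\theta+c^+)+O(z^{-s-1}),\qquad
-z^{1-s}\bigl(D\log(\theta/\theta_1)+c^-\bigr)+O(z^{-s}).
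\]
By (\ref{exact}), we obtain (\ref{ind}) with $s+1$ in place of $s$.

In the limit, (\ref{wave}) solves $H^\pm\psi=0$ to all orders. At the first
step $R^+=2u$ and $D=2\pa_x$, so that
\begin{equation}\label{p1}
p(z)=-U_1z^{-1}+O(z^{-2}).
\end{equation}

\section{Reduction to the quadrisecant identities}
Let $\varepsilon$ be a formal parameter and $z_i=1/(i\varepsilon)$ for
$i=1,2,3$. Put $p_i=p(z_i)$ and
\[
f^i=\theta(Z+p_i),\qquad \bar f^i=\Lambda(z_i)^{-1}\theta(Z+p_i-U_0),\qquad
\Delta^{ij}=f^i\bar f^j-f^j\bar f^i .
\]
These are series in $\varepsilon$, and statements about their zeros and
poles refer to each coefficient. We note that a series with entire
coefficients and the factors of automorphy of $\theta(Z+q(\varepsilon))$ is
a multiple of it by an element of $\IC((\varepsilon))$. Indeed, after the
shift $Z\to Z-q(\varepsilon)$ every coefficient is a multiple of $\theta$.

On the zero set of $\tau=\tau_0$, eq.\ (\ref{chi}) with $\cE^\pm=0$ gives
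\[
2\tau_x\,\pa_x\begin{pmatrix}\chi_0\\ \chi_{-1}\end{pmatrix}
=\begin{pmatrix}\tau_{xx}+\tau_y&-2\tau_1\\
-2\tau_{-1}&\tau_{xx}-\tau_y\end{pmatrix}
\begin{pmatrix}\chi_0\\ \chi_{-1}\end{pmatrix}.
\]
The matrix is independent of $z$ and has trace $2\tau_{xx}$. We take the
determinant of the solutions for $z_i$ and $z_j$ and remove the exponential
factors. This gives
\begin{equation}\label{res}
\theta_x(\pa_x+\kappa)\Delta^{ij}=\theta_{xx}\Delta^{ij}\quad
\mbox{on }\Theta,\qquad
\kappa=z_i+z_j-\frac{\pa^2Q}{\pa n\,\pa x}.
\end{equation}

Since $\kappa^{-1}=O(\varepsilon)$, the operator $\pa_x+\kappa$ has the
inverse $\sum_{k\ge0}\kappa^{-k-1}(-\pa_x)^k$. In analogy with the
Gram-type Pfaffian elements of \cite{HO}, we define
\[
G^{ij}=(\pa_x+\kappa)^{-1}\bigl(\Delta^{ij}/\theta^2\bigr).
\]
This series is holomorphic off $\Theta$. Near a point of $\Theta$ with
$\theta_x\ne0$ we have
\[
(\pa_x+\kappa)\Bigl(G^{ij}+\frac{\Delta^{ij}}{\theta_x\theta}\Bigr)
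=\frac1\theta\,(\pa_x+\kappa)\frac{\Delta^{ij}}{\theta_x}.
\]
The right-hand side is holomorphic by (\ref{res}), and hence so is
$G^{ij}+\Delta^{ij}/(\theta_x\theta)$. It follows that $\theta G^{ij}$ is
entire and equals $-\Delta^{ij}/\theta_x$ on $\Theta$. Comparing factors of
automorphy, we find
\[
\theta G^{ij}=\gamma^{ij}\,\theta(Z+p_i+p_j-U_0),\qquad
\gamma^{ij}\in\IC((\varepsilon)).
\]
For $i\ne j$ we have $\gamma^{ij}\ne0$, because
$\Delta^{ij}=(j^2-i^2)\varepsilon^2\theta\theta_{-1}+O(\varepsilon^3)$.

The cyclic sums $\sum f^1\Delta^{23}$ and $\sum\bar f^1\Delta^{23}$ are
determinants with two equal rows. Hence $\sum f^1\theta G^{23}$ and
$\sum\bar f^1\theta G^{23}$ vanish on $\Theta$, and their quotients by
$\theta$ are again multiples of translates of $\theta$. With $q_0=U_0/2$
and $q_i=p_i-U_0/2$, this reads
\begin{equation}\label{fay}
\begin{aligned}
&\sum_{\rm cyclic}\gamma^{23}\,\theta(Z+q_0+q_1)\,\theta(Z+q_2+q_3)\\
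&\hspace{30mm}=\gamma^+\theta(Z)\,\theta(Z+q_0+q_1+q_2+q_3),\\
&\sum_{\rm cyclic}\frac{\gamma^{23}}{\Lambda(z_1)}\,
\theta(Z-q_0+q_1)\,\theta(Z+q_2+q_3)\\
&\hspace{30mm}=\gamma^-\theta(Z)\,\theta(Z-q_0+q_1+q_2+q_3),
\end{aligned}
\end{equation}
where $\gamma^\pm\in\IC((\varepsilon))$. These relations have the shape of
Fay's identity \cite{F}.

Let $K(Z)\in\IC^{2^g}$ be the vector of theta functions of second order.
Its components are linearly independent, and
$\theta(Z+q)\theta(Z-q)=K(Z)\cdot K(q)$. So (\ref{fay}) says that, for each
choice of sign, the four vectors
\begin{equation}\label{quad}
\begin{aligned}
&K\Bigl(\frac{\pm q_0+q_1+q_2+q_3}2\Bigr),&&
K\Bigl(\frac{\pm q_0+q_1-q_2-q_3}2\Bigr),\\
&K\Bigl(\frac{\pm q_0-q_1+q_2-q_3}2\Bigr),&&
K\Bigl(\frac{\pm q_0-q_1-q_2+q_3}2\Bigr)
\end{aligned}
\end{equation}
are linearly dependent over $\IC((\varepsilon))$.

We next replace the formal series by actual points. The vanishing of the
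$4\times4$ minors of both quadruples defines a germ of an analytic set at
the origin of the space of $(p_1,p_2,p_3)\in\IC^{3g}$. Our formal curve
satisfies its equations. Choose a linear form $\lambda$ with
$\lambda(U_1)\ne0$. By (\ref{p1}), the function
$\prod_i\lambda(p_i)\prod_{i<j}\lambda(p_i-p_j)$ is not zero on the formal
curve. By the analytic Nullstellensatz it does not vanish on the germ.

There are thus arbitrarily small, distinct, non-zero vectors $p_1,p_2,p_3$
for which both quadruples are linearly dependent. Since $U_0\ne0$ in $X$,
we then have
\begin{equation}\label{distinct}
2q_i\ne0,\qquad q_i\pm q_j\ne0\qquad\mbox{in }X\qquad
(0\le i,j\le3,\ i\ne j).
\end{equation}
In particular, each quadruple gives four distinct points of the Kummer
variety $X/\{\pm1\}\subset\mathbb{P}^{2^g-1}$.

We now use two published theorems on an indecomposable ppav $X$.
\begin{itemize}
\item If three distinct points of the Kummer variety are collinear, then
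$X$ is a Jacobian (Krichever \cite{Kr3}).
\item Let $q_0,\ldots,q_3$ represent distinct points of $X$, none of order
two. If both quadruples (\ref{quad}) satisfy a linear relation with
non-zero coefficients, then $X\in\overline{\cP}_g$ (Grushevsky and
Krichever \cite{GK}, part (B) of their main theorem and its corollary).
\end{itemize}
If one of our two relations has a zero coefficient, the first theorem shows
that $X$ is a Jacobian, and so $X\in\overline{\cP}_g$ \cite{B}. Otherwise
the second theorem applies, by (\ref{distinct}). This proves (C).

\section{Concluding remarks}
We have obtained two converses to the reduction of \cite{K}. Among
solutions of the 2-component KP hierarchy with non-zero coupling, the
conditions $\cT_{\pm1}=0$ on (\ref{slice}) already imply the whole
symmetry. For theta functions, the three equations (\ref{bilin}) already
imply the existence of the wave function (\ref{wave}), and they place the
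abelian variety in the closure of the Prym locus. No assumption is made on
the singularities of $\Theta$, on the simplicity of $X$, or on the subgroup
generated by the vectors $U_j$.

As in \cite{GK}, the conclusion of (C) allows limits of Prym varieties. We
have proved (B) for smooth coverings only, and have not decided whether
every indecomposable point of the boundary admits a theta solution.

\section*{Appendix}
Here we prove the identity (\ref{triple}) and the properties (i) and (ii)
used in Section 4.

\medskip\noindent
{\it The operator identity.}
Write $H^+=P_n-2r_nT^{-1}$ and $H^-=M_n-2T$, where
\[
P_n=\pa_x^2-\pa_y+2u,\qquad M_n=\pa_x^2-2\ell_x\pa_x+\pa_y+\mu,\qquad
\mu=\ell_x^2-\ell_y+m_{xx}.
\]
The terms of (\ref{triple}) containing $T$ agree because
$P_n+2\ell_{xx}=P_{n+1}$. Those containing $T^{-1}$ agree because
\[
r_nM_{n-1}=e^{\ell_n}(\pa_x^2+\pa_y+2u_n)e^{-\ell_{n-1}}
=(M_n-2\ell_{xx})\,r_n .
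\]
The remaining terms require
$[P_n,M_n]+2\ell_{xx}(P_n+M_n)=4(r_{n+1}-r_n)$. On the left the
differential operators of positive order cancel, leaving
\[
\mu_{xx}-\mu_y-2u_{xx}-2u_y+4\ell_xu_x+2\ell_{xx}(\mu+2u).
\]
With $2u=m_{xx}-\ell_{xx}$, this is the right-hand side of (\ref{K3}).

\medskip\noindent
{\it Exceptional subvarieties.}
An irreducible theta divisor is normal, by a theorem of Ein and Lazarsfeld
\cite{EL}. As for the KP equation \cite{S1,Ma,ACP}, the difficulty comes
from subvarieties of $\Theta$ that are invariant under the first flow. The
idea of treating them through the smoothness of $\Theta$ in codimension one
is used in \cite{Ma,ACP}. Here all the translates $\Theta_n$ have to be
treated together.

Call an irreducible subvariety $\Sigma\subset X$ of codimension two
\emph{exceptional} if it is invariant under translation by $\IC U_1$ and
lies in every $\Theta_n$. Let $I$ be the ideal sheaf generated by all
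$\pa_x^j\theta_n$ ($j\ge0$, $n\in\IZ$). Its zero set lies in
$\{\theta=\theta_x=0\}$, so every exceptional $\Sigma$ is a component of
it. Since $I$ is stable under $\pa_x$, it is invariant under $\IC U_1$, and
hence under the Zariski closure $Y$ of this subgroup. Thus $I$ and $\Sigma$
are pulled back from $X/Y$.

Fix an exceptional $\Sigma$. Let $(\cO,\mathfrak m)$ be the local ring of
$X$ along $\Sigma$. It is regular of dimension two, with residue field
$L=\IC(\Sigma)$. We write $I$ also for the ideal in $\cO$. By normality, a
local equation of $\Theta_n$ does not lie in $\mathfrak m^2$. So
$I\not\subset\mathfrak m^2$, and we can write
\[
I=(a,b^k),\qquad \mathfrak m=(a,b),\qquad k\ge1,
\]
with $a,b$ pulled back from $X/Y$. In particular $a_x=b_x=0$.

Each $\Theta_n$ has a local equation
\[
h_n=a-\tilde\rho_nb^k,\qquad\tilde\rho_n\in\cO .
\]
For $k\ge2$ this follows from $h_n\in I\setminus\mathfrak m^2$. For $k=1$
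it holds after a general constant multiple of $a$ is added to $b$. Let
$\rho_n\in L$ be the residue of $\tilde\rho_n$. We claim that
\begin{equation}\label{nondeg}
\mbox{either $\pa_x\rho_0\ne0$, or $\rho_n\ne\rho_0$ for some $n$.}
\end{equation}
Otherwise the ideal $(h_0,b^{k+1})$ would contain all $h_n$ and be stable
under $\pa_x$. It would then contain $I$, whereas it does not contain
$b^k$.

Let $\nu$ be the monomial valuation with $\nu(a)=k$ and $\nu(b)=1$. Its
graded ring is $L[a,b]$, and $h_n$ has the leading form
$\bar h_n=a-\rho_nb^k$. The elements of $\cO$ with $\nu\ge j$ form the
ideal $\sum_{ik+l\ge j}I^i\mathfrak m^l$. So $\nu$ depends only on $I$ and
$\Sigma$. For a constant vector field $D$ put
\[
e(D)=\max\{0,\ k-\nu(Da),\ 1-\nu(Db)\}\ \le k .
\]
Then $D$ lowers $\nu$ by at most $e(D)$. Moreover, $e(D)=0$ if and only if
$DI\subset I$. In particular $e(\pa_x)=0$, and $\pa_x$ acts on the graded
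ring through the coefficient field $L$.

If $e=e(D)>0$, the leading part of $D$ is the $L$-linear derivation
\[
\delta=c\,b^{k-e}\pa_a+c'\pa_b,\qquad (c,c')\ne(0,0),
\]
where $c'=0$ unless $e=1$. The coefficients $c,c'\in L$ are killed by
$\pa_x$, because $Da$ and $Db$ are. We have
$\delta\bar h_n=(c-kc'\rho_n)b^{k-e}$. By (\ref{nondeg}), therefore,
\begin{equation}\label{move}
\delta\bar h_n\ne0\qquad\mbox{for some }n .
\end{equation}

We define $\cB$ to consist of the meromorphic functions with $\nu\ge0$ at
every exceptional $\Sigma$. We define $\cV$ to consist of the fields with
$e(D)=0$ at every exceptional $\Sigma$. If there is no exceptional
subvariety, no condition is imposed.

\medskip\noindent
{\it Proof of {\rm (i)}.}
Translation by $U_0$ preserves $I$ and permutes the exceptional
subvarieties, so it preserves $\cB$. The quotient $\theta_n/h_n$ is
holomorphic and non-zero at a general point of $\Sigma$. Hence replacing
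$\theta_n$ by $h_n$ changes the logarithmic derivatives in (i) by elements
of $\cO$, and changes $r$ by a unit. Since $\nu(h_n)=k$ for all $n$,
everything in (i) follows except the assertion $\pa_y\in\cV$.

Fix $\Sigma$. Attach the indices 2 and 3 to the quantities $e,\delta,c,c'$
of $\pa_y$ and $\pa_t$ respectively. Eqs.\ (\ref{K1}) and (\ref{K2}) give,
for all $n$,
\begin{align}
\nu\left(3\pa_y^2\log h_n-4\pa_x\pa_t\log h_n\right)&\ge0,\label{v1}\\
\nu\left(\pa_t\log(h_{n+1}/h_n)\right)&\ge-e_2 .\label{v2}
\end{align}
Suppose that $e_2>0$.

If $e_3<2e_2$, the part of degree $-2e_2$ in (\ref{v1}) gives
$\bar h_n\delta_2^2\bar h_n=(\delta_2\bar h_n)^2$. Neither
$\delta_2\bar h_n$ nor $\delta_2^2\bar h_n$ contains $a$. Hence
$\delta_2\bar h_n=0$ for all $n$, contrary to (\ref{move}).

So $k\ge e_3\ge2e_2\ge2$, and therefore $c_3'=0$ and $c_3\ne0$. By
(\ref{v2}), the quotient
$\delta_3\bar h_n/\bar h_n=c_3b^{k-e_3}/\bar h_n$ is independent of $n$.
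Thus all $\rho_n$ are equal to one element $\rho$, and $\rho_x\ne0$ by
(\ref{nondeg}). With $\bar h=a-\rho b^k$ we have
\[
\pa_x\delta_3\log\bar h=c_3\rho_xb^{2k-e_3}/\bar h^2\ne0 .
\]
This term must cancel in (\ref{v1}). Hence $e_3=2e_2$ and
\[
3\bar h\,\delta_2^2\bar h-3(\delta_2\bar h)^2=4c_3\rho_xb^{2k-e_3}.
\]
It follows that $\delta_2^2\bar h=0$ and $\delta_2\bar h\ne0$. But
$\delta_2^2\bar h=(k-e_2)c_2'\,\delta_2\bar h/b$ and $k>e_2$, so $c_2'=0$.
We obtain $\rho_x=-3c_2^2/(4c_3)$, and thus $\rho_{xx}=0$.

For a general $Z\in\Sigma$, the rational function $\rho$ then satisfies
$\rho(Z+xU_1)=\rho(Z)+x\rho_x(Z)$ with $\rho_x(Z)\ne0$. This is impossible,
since $Z+xU_1$ returns arbitrarily close to $Z$ in $X$ for arbitrarily
large real $x$. Therefore $e_2=0$.

\medskip\noindent
{\it Proof of {\rm (ii)}.}
The restriction $\varphi=(\theta R^-)|_\Theta$ is a meromorphic section of
$\cO_\Theta(\Theta)$. We first derive two expressions for it. By
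(\ref{closed}), $R^+-\pa_xR^-=R^+_1$ has no pole along $\Theta$. Hence
\begin{equation}\label{f1}
\theta_x\varphi=-(\theta^2R^+)|_\Theta .
\end{equation}
Define $R^{(n)}$ for $n\in\IZ$ by $R^{(0)}=0$ and
$R^{(n+1)}=R^{(n)}+R^-_n$. These functions belong to $\cB$ and satisfy
$\pa_xR^{(n)}=R^+-R^+_n$. Suppose that $\Theta_n\ne\Theta$. By
(\ref{pole}), the function $\theta\theta_nR^{(n)}$ is entire, and
$R^{(n)}-R^-$ has no pole along $\Theta$. Hence
\begin{equation}\label{f2}
\theta_n\varphi=(\theta\theta_nR^{(n)})|_\Theta .
\end{equation}

We now show that $\varphi$ has no pole along any irreducible divisor
$\Sigma$ of $\Theta$. If $\Sigma\not\subset\Theta_n$ for some $n$, this
follows from (\ref{f2}).

Suppose next that $\theta(Z+xU_1)\not\equiv0$ for some $Z\in\Sigma$. Take
linear coordinates $(x,s)$ centred at $Z$, with $x$ along $U_1$. Choose
$\eta>0$ so that $\theta\ne0$ for $|x|=\eta$ and small $s$. For general $s$
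the zeros of $\theta$ in $|x|<\eta$ are simple, and $R^+$ has no residue at
them, by (\ref{closed}). So $\Phi=\theta\int_\eta^xR^+dx$ is single-valued
and holomorphic in $x$ on the disc. By continuity the period over
$|x|=\eta$ vanishes for all small $s$, so $\Phi$ is holomorphic in $(x,s)$
near that circle. Cauchy's formula extends it holomorphically to a
neighbourhood of $Z$. Since $\theta^2R^+=\theta\Phi_x-\theta_x\Phi$,
eq.\ (\ref{f1}) gives $\varphi=\Phi|_\Theta$ there.

In the remaining case $\Sigma$ lies in every $\Theta_n$. It is also a
component of the proper, $\IC U_1$-invariant subvariety
$\{Z:\theta(Z+xU_1)\equiv0\}$ of $\Theta$. So $\Sigma$ is exceptional.
The discrete valuation ring $\cO/(h_0)$ has the uniformizer $b$, and an
element of $\cO$ with $\nu\ge j$ has order at least $j$ in it. The elements
$h_0^2R^+$ and $h_0h_nR^{(n)}$ of $\cO$ have $\nu\ge2k$. So the right-hand
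sides of (\ref{f1}) and (\ref{f2}) vanish to order at least $2k$ along
$\Sigma$. By (\ref{nondeg}), either $\pa_xh_0$ or some $h_n$ has order
exactly $k$. Therefore
\begin{equation}\label{order}
\mbox{$\varphi$ vanishes to order at least $k$ along $\Sigma$.}
\end{equation}

Since $\Theta$ is normal, $\varphi$ is holomorphic. The exact sequence
$0\to\cO_X\to\cO_X(\Theta)\to\cO_\Theta(\Theta)\to0$ shows that
$H^0(\cO_\Theta(\Theta))$ has dimension $g$, so it is spanned by the first
derivatives of $\theta$. Thus $\varphi=D\theta|_\Theta$ for a constant
vector field $D$.

Now $R^--D\log\theta$ has no pole along $\Theta$. By (\ref{closed}),
neither has $R^+-\pa_xD\log\theta$, which is therefore a constant. Then
$R^--D\log(\theta/\theta_1)$ is killed by $\pa_x$, and it is constant by
(\ref{pole}). This proves (\ref{exact}).

It remains to check that $D\in\cV$. By (\ref{order}) we have
$Dh_0\in(h_0,b^k)=I$ at every exceptional $\Sigma$. Translating by $nU_0$,
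we get $Dh_n\in I$ for all $n$. Since $D$ commutes with $\pa_x$, it
preserves $I$ at every exceptional $\Sigma$, as required.

\end{document}
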